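# dynamical correlations in the half-filled Hubbard chain

Claude

*Autonomous unpublished manuscript*

**Lecture 1: INTRODUCTION**

The Bethe Ansatz of Lieb and Wu [1] determines the excitations of the Hubbard chain. Andrei's lectures [2] construct these spinons and holons with their dispersions and S-matrices, and observe that removing an electron leaves a superposition of them. The coefficients of that superposition, the form factors, are not computed there, and correlation functions valid on all energy scales are named as an open problem. We solve this problem for the electron and the spin at half filling, for every $U>0$.

Exact results have so far been obtained in two limits. At strong coupling the spin response is that of the Heisenberg chain, whose form factors follow from vertex operators [3-5], and the electron Green function reduces to a spin-chain correlator [6]. At weak coupling and low energy, field theory gives the spectral function [7].

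At intermediate $U$, Essler and Korepin proposed an expression for the two-spinon form factor [8]. Threshold exponents are known [9], and the dominant singular weights have been treated by the pseudofermion method [10]. We know of no earlier derivation of the full expansion.

Our construction uses the Yangian found by Uglov and Korepin [11]. It also builds on the relation between the half-filled chain and an inhomogeneous Heisenberg chain [12], which has been used to map states perturbatively [13].

In Lecture 2 we prove a formula for matrix elements on a finite chain. That part is rigorous. In Lecture 3 we take the thermodynamic limit, using two standard premises which we do not prove:

1. The translation invariant ground state is unique and has the Lieb-Wu energy.
2. In the Heisenberg chain the infinite-volume limit may be taken term by term in the spinon basis, with the form factors of Jimbo and Miwa [3].

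In Lecture 4 we evaluate the leading continua and test them in both limits.

**The result.**

We set the hopping to one and write $u=U/4$:

$$H=-\sum_{y,\sigma}(c^\dagger_{y\sigma}c_{y+1\sigma}+h.c.)+UV,\qquad V=\tfrac12\sum_y(n_y-1)^2. \tag{1}$$

An excited state contains $N$ spinons with rapidities $\Lambda_a$, and $m$ holons or antiholons with parameters $k_h\in[-\pi,\pi]$. To it we attach the numbers

$$\theta_l=\int_0^\infty \frac{dp\,J_l(p)}{p\cosh up}\Big[\sum_{a}\sin\big(p\Lambda_a+\tfrac{l\pi}2\big)+e^{-up}\sum_h\sin\big(p\sin k_h+\tfrac{l\pi}2\big)\Big], \tag{2}$$

where $J_l$ is a Bessel function. The first two give the known energy and momentum [2,14],

$$E=2\theta_1+\sum_h\big(\tfrac U2+2\cos k_h\big),\qquad P=\tfrac{N\pi}2-\theta_0-\sum_hk_h+P_O . \tag{3}$$

Here $P_O=\pi/2$ for states created by the electron operator and $P_O=0$ for the spin.

For $O=c_\sigma$ (with $m,N$ odd) and $O=S^z$ (with $m,N$ even) we shall find

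$$\langle O^\dagger_x(t)O_0\rangle=\sum_{m,N}\frac1{m!\,N!}\int\prod_h\frac{dk_h}{2\pi}\prod_ad\Lambda_a\;\mathcal W\,\mathcal D\;e^{iPx-iEt}, \tag{4}$$

$$\mathcal D=\frac{\exp\Big[-\sum_{l\ge1}\Big(l\,\theta_l^2+2\theta_l\sum_h\sin l(k_h+\frac\pi2)\Big)\Big]}{\prod_{h<h'}4\cos^2\frac12(k_h+k_{h'})}. \tag{5}$$

For the electron, $\mathcal W=\sum\|Mf\|^2$, summed over the spinon spins. For the spin there is an extra factor $4\sin^2(P/2)$.

The vector $f\in(\mathbb C^2)^{\otimes m}$ is a Heisenberg form factor: the amplitude for removing $m$ sites with inhomogeneities $\sin k_h$ and leaving $N$ spinons. The matrix $M$ is obtained by finite linear algebra on $m$ sites, and we give it for $m=1,2$. For $m=0$, $Mf$ is replaced by the Heisenberg spin form factor $F$ of eq. (17).

Each holon costs at least the Mott gap $\Delta$, its energy at $k=\pi$. The $m=1$ terms therefore give the entire spectral function below $3\Delta$, and the $m=0$ terms the entire spin structure factor below $2\Delta$.

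## Lecture 2: The Finite Chain

We let the hopping amplitudes of an open chain move as a Toda lattice. If they start out uniform, only the two ends are disturbed, so the bulk remains the Hubbard chain. The advantage is that the eigenvalues of the Lax matrix stay fixed, and matrix elements become algebraic functions which can be determined from their singularities.

**The moving lattice.**

Put $c_y=(-i)^yd_y$ and $T_y=\sum_\sigma(d^\dagger_{y\sigma}d_{y+1\sigma}-h.c.)$. With hopping amplitudes $a_y$ on $L$ sites, the Schrödinger equation is

$$\dot\psi=\mathcal B\psi,\qquad \mathcal B=\sum_{y=1}^{L-1}a_yT_y-iUV. \tag{6}$$

Choose real numbers $\lambda_1>\dots>\lambda_L$ and weights $w_j>0$. Let $\pi_y$ be the monic orthogonal polynomials of this measure. For a set $A$ of labels write $w_A=\prod_{j\in A}w_j$, and let $\Delta_A$ be the Vandermonde determinant of its $\lambda_j$. Define

$$D_y=\sum_{|A|=y}w_A\Delta_A^2,\qquad \nu_y=\frac{D_y}{D_{y-1}},\qquad \phi_j(y)=\sqrt{\frac{w_j}{\nu_y}}\;\pi_{y-1}(\lambda_j). \tag{7}$$

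The $\phi_j$ are the orthonormal eigenvectors of a Jacobi matrix $\mathcal J$. Its off-diagonal entries are $a_y=\sqrt{\nu_{y+1}/\nu_y}$, and we call its diagonal entries $b_y$.

We use Moser's solution of the open Toda lattice [15]. If $w_j(t)=w_je^{2\lambda_jt}$, then

$$\dot a_y=a_y(b_{y+1}-b_y),\qquad \dot b_y=2(a_y^2-a_{y-1}^2),\qquad a_y^2=\tfrac14\partial_t^2\ln D_y . \tag{8}$$

Moreover each $\phi_j$ solves the one-particle version of (6), and $\mathcal J\to\mathrm{diag}(\lambda)$ exponentially fast as $t\to\infty$.

**The conserved charges.**

Consider the following extension of the generator of [11]:

$$\vec Q=\sum_{y,y'}\mathcal J_{yy'}\,d_y^\dagger\frac{\vec\sigma}2d_{y'}-U\sum_{y<y'}\vec S_y\times\vec S_{y'}. \tag{9}$$

We claim that $\partial_tQ=[\mathcal B,Q]$. At order $U^0$ this is the Lax equation. At order $U^2$ it holds because $V$ commutes with every $\vec S_y$. At order $U$ it reduces, bond by bond, to

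$$[T_1,\vec S_1\times\vec S_2]=-i[V,\vec j\,],\qquad \vec j=d_1^\dagger\tfrac{\vec\sigma}2d_2+h.c.$$

Both sides are Hermitian spin vectors, and they have matrix elements only between the triplet and the singlets of two electrons. It suffices to apply the $z$ components to $(d^\dagger_{1\uparrow}d^\dagger_{2\downarrow}+d^\dagger_{1\downarrow}d^\dagger_{2\uparrow})|0\rangle$. Both give $i(d^\dagger_{1\uparrow}d^\dagger_{1\downarrow}-d^\dagger_{2\uparrow}d^\dagger_{2\downarrow})|0\rangle$.

The substitution $d_\downarrow\leftrightarrow d^\dagger_\downarrow$, $U\to-U$ changes $\mathcal B$ only by a constant. It turns $\vec S$ and $\vec Q$ into the charge generators $\vec\eta$ and $\tilde Q$, which are therefore also conserved.

**The basis.**

At $\mathcal J=\mathrm{diag}(\lambda)$, split the Fock space into sectors $\mathcal F_R$, where $R$ is the set of empty or doubly occupied sites and $m=|R|$. Each sector is a product of $L-m$ spin doublets and $m$ charge doublets.

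A product of spin-$\frac12$ evaluation modules of the Yangian is irreducible unless two parameters differ by $iU$ [16]. Since our $\lambda_j$ are real, $\mathcal F_R$ is irreducible under $S,Q,\eta,\tilde Q$. It is generated by $\Omega_R=\prod_{h\in R}d_{h\uparrow}|\Uparrow\rangle$, where $|\Uparrow\rangle$ has one up electron on every site.

For general weights define

$$|R\rangle=\prod_{h\in R}\Big(\sum_y\phi_h(y)d_{y\uparrow}\Big)|\Uparrow\rangle .$$

This state has no down electrons, so $e^{-iUmt/2}|R\rangle$ solves (6).

Because the $a_y$ decay exponentially, the wave operator from $t=\infty$ exists and is unitary. It intertwines the four conserved generators and sends $\Omega_R$ to $\pm|R\rangle$. Fixing the sign in each sector, we obtain a unitary intertwiner $\Theta$ with $\Theta\,\Omega_R=|R\rangle$. It is unique by irreducibility. For $v\in\mathcal F_R$, the vector $e^{-iUmt/2}\Theta v$ solves (6), and

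$$\Theta v=\mathcal P_v(S,Q,\eta,\tilde Q)\,|R\rangle, \tag{10}$$

where the polynomial $\mathcal P_v$ does not depend on the weights. These vectors span all $4^L$ states, so no string hypothesis is needed.

Adjacent spin doublets with parameters $\lambda,\lambda'$ are exchanged by the unitary intertwiner

$$\check R=\frac{U+i(\lambda-\lambda')\Pi}{U+i(\lambda-\lambda')}, \tag{11}$$

where $\Pi$ permutes the two spins. We write $v_{A,R,A'}$ for the vector $v$ reordered in this way, with the labels in $A$ first, then those in $R$, then the remaining ones $A'$.

**The matrix elements.**

Let $v\in\mathcal F_\emptyset$ and $v'\in\mathcal F_R$. We treat two cases:

- $O=S^z_{\le x}=\sum_{y\le x}S^z_y$, with $m$ even and $\mathcal N=D_x$;
- $O=d_{x\sigma}$, with $m$ odd and $\mathcal N=\sqrt{D_{x-1}D_x}$.

With $r=x-\lceil m/2\rceil$, we shall prove

$$\langle\Theta v'|O|\Theta v\rangle=\frac{\sqrt{w_R}}{\mathcal N}\sum_{\substack{|A|=r\\A\cap R=\emptyset}}w_A\Delta_A^2\prod_{j\in A,\,h\in R}(\lambda_h-\lambda_j)\;\langle v'_{A,A'}|M|v_{A,R,A'}\rangle. \tag{12}$$

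For $m=0$, $M$ is the total $S^z$ of the spins in $A$. For $m>0$, $M$ maps the $m$ spin doublets labelled by $R$ to the $m$ charge doublets. It depends only on $U$ and the $\lambda_h$ with $h\in R$, and it is defined by the case $L=m$, $r=0$ of (12).

For the proof put $Y=\mathcal N\langle\Theta v'|O|\Theta v\rangle/\sqrt{w_R}$.

*$Y$ is rational.* Call a function of the weights admissible if it is a polynomial divided by a product of $D_y$'s. Each Fock component of $|R\rangle$ equals $\sqrt{w_R}\,\prod\sqrt{\nu_y}$ times an admissible function, the product running over evenly occupied sites.

The generators preserve this form, because every term containing $a_y$ changes the parity of both sites $y$ and $y+1$. By (10) every $\Theta v$ has this form. In the matrix element the square roots pair up, except for one $\sqrt{\nu_x}$ in the electron case, which $\mathcal N$ absorbs. Hence $Y$ is admissible.

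*$Y$ has no pole at $D_y=0$ for $y<L$.* The polynomial $D_y$ is irreducible. Indeed, it is homogeneous and of degree one in each weight, so a factorization would split the labels into two groups and fix how many elements of $A$ lie in each. But all sets $A$ occur.

Also $\dot D_y$ is not proportional to $D_y$. Through a generic complex point of $D_y=0$ there thus passes a Toda trajectory on which $D_y$ has a simple zero at $t=0$ and no other $D$ vanishes.

By (8), $a_y=\pm i/2t+O(1)$ there, while the other amplitudes stay bounded. So

$$\mathcal B=K/t+O(1),\qquad K=\pm\tfrac i2T_y .$$

The one-particle eigenvalues of $K$ on the bond are $\pm\frac12$, so its spectrum lies in $[-1,1]$.

The ket continues analytically to a solution of (6), and the bra to a solution of $\partial_t\tilde\psi=-\tilde\psi\mathcal B$. Both are Laurent series in $t^{1/2}$. Comparing leading powers gives

$$\psi=t^{-1}\psi_0+t^{-1/2}\psi_1+O(1),\qquad\tilde\psi=t^{-1}\tilde\psi_0+t^{-1/2}\tilde\psi_1+O(1),$$

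where $K=-1,-\frac12$ on $\psi_0,\psi_1$ and $K=1,\frac12$ on $\tilde\psi_0,\tilde\psi_1$.

An operator $O'$ that is at most quadratic in the fermions of sites $y,y+1$ changes $K$ by at most one. Its $t^{-2}$ and $t^{-3/2}$ terms therefore vanish, and

$$\tilde\psi\,O'\psi=O(1/t). \tag{13}$$

If $D_y$ appears in $\mathcal N$, (13) gives $Y=O(t^{-1/2})$. Since $Y$ is meromorphic, it is regular.

If $D_y$ does not appear in $\mathcal N$, use $\partial_t(\tilde\psi O\psi)=\tilde\psi[O,\mathcal B]\psi$. For the spin, the commutator is $a_x$ times a bilinear, with $x\ne y$. For the electron, it is $a_xd_{x+1}-a_{x-1}d_{x-1}$ plus an operator on site $x$, with $x\neq y,y+1$. In both cases the coefficients are bounded and (13) applies. A Laurent series in $t^{1/2}$ whose derivative is $O(1/t)$ has no negative powers, so $Y$ is again regular.

*$Y$ is a sum over subsets.* Since $D_L\propto\prod w_j$, we have shown that $Y$ is a Laurent polynomial. For positive weights $\Theta$ is unitary, so $|Y|\sqrt{w_R}\le\text{const}\cdot\mathcal N$.

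Letting one weight tend to $0$ or $\infty$ shows that its exponents in $Y\sqrt{w_R}$ lie in $[0,1]$. Thus $Y$ is independent of the $w_h$ with $h\in R$, and of degree at most one in each other weight. It is homogeneous of degree $r$, so $Y=\sum_{|A|=r}Y_Aw_A$. For $r=0$ it is a constant, which justifies the definition of $M$.

*The coefficients.* Multiply the weights in $A$ by a large number and divide those in $A'$ by it. In the limit $\mathcal J$ splits into three blocks, with spectra labelled by $A$, $R$ and $A'$.

By (7), the middle block has weights $\hat w_h=w_h\prod_{j\in A}(\lambda_h-\lambda_j)^2$. Marking its quantities by hats, we have

$$\mathcal N\simeq w_A\Delta_A^2\,\hat{\mathcal N},\qquad \phi_h\to\hat\phi_h\;\mathrm{sgn}\prod_{j\in A}(\lambda_h-\lambda_j).$$

The generators become coproducts of those of the blocks. By uniqueness, $\Theta$ tends to the reordering (11) followed by the product of the three block maps, times the signs just found.

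No fermionic sign arises from the left block, since an even number of fermion operators acts on the middle one. For $m>0$, the part of $S^z_{\le x}$ in the left block does not contribute, because the two states of the middle block are orthogonal. The matrix element therefore tends to

$$\frac{\sqrt{w_R}}{\hat{\mathcal N}}\prod_{j\in A,\,h\in R}(\lambda_h-\lambda_j)\,\langle v'_{A,A'}|M|v_{A,R,A'}\rangle .$$

It also tends to $\sqrt{w_R}\,Y_A/(\Delta_A^2\hat{\mathcal N})$. This determines $Y_A$ and proves (12).

**The matrix $M$.**

For $m=1$, $M$ is $d_\sigma$ on a single site.

For $m=2$, write $\lambda=\lambda_1-\lambda_2$. Applying $\tilde Q^z$ to the charge triplet and normalizing gives the image of the charge singlet. It contains the singly occupied spin singlet with an amplitude of modulus $2a_1/\sqrt{\lambda^2+U^2}$, where $a_1=\lambda\sqrt{w_1w_2}/D_1$. Up to a phase,

$$M=\frac{\lambda}{\sqrt{\lambda^2+U^2}}\,|\text{charge singlet}\rangle\langle\text{spin triplet},\,S^z=0|. \tag{14}$$

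For larger $m$ one evaluates (10) on $m$ sites, at any convenient weights.

When two $\lambda_h$ meet, the last bond $a_{m-1}$ vanishes linearly. This bond is the only way to change the parity of the last site, so $M$ vanishes as well. These zeros cancel the poles of (5).

## Lecture 3: The Infinite Chain

Now take $L$ even and

$$\lambda_j=2\cos\kappa_j,\qquad w_j=\frac{2\sin^2\kappa_j}{L+1},\qquad\kappa_j=\frac{\pi j}{L+1}.$$

At $t=0$ this gives $a_y=1$ and $b_y=0$. We write $s=-\lambda/2$.

**The spin problem.**

Let $\mathcal U_j$ and $\mathcal V_j$ be the reorderings that bring label $j$ to the front and to the back. Let $C$ move the first tensor factor to the end. The Bethe vectors of the periodic Heisenberg chain with inhomogeneities $s_j$ solve Yang's eigenvalue problem (Lecture 2 of [2]):

$$\mathcal V_jv=z(s_j)\,C\,\mathcal U_jv,\qquad z(s)=\prod_{\text{roots }\mu}\frac{\mu-s+iu}{\mu-s-iu}. \tag{15}$$

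We take $v$ to be the antiferromagnetic vector. We take $v'$ to be a Bethe vector on the labels outside $R$, with eigenvalue $z'$, times any charge vector. Put $g=z'/z$.

Moving the labels of $A$ to the back in both vectors gives, for $m>0$,

$$\langle v'_{A,A'}|M|v_{A,R,A'}\rangle=\prod_{j\in A}g(s_j)\;\langle v'|M|v_{R,\,\text{rest}}\rangle. \tag{16}$$

The last factor is independent of $A$, since (11) is unitary. It is a component of $Mf$, where $f$ is the overlap of $v_{R,\,\text{rest}}$ with the spin part of $v'$. In infinite volume, $f$ is the trace in [3] of $m$ type I and $N$ type II vertex operators, and it does not depend on the other inhomogeneities.

For $m=0$, let $F_j=\langle\mathcal U_jv'|S^z_1|\mathcal U_jv\rangle$. Because $S_1^z+S_2^z$ commutes with $\check R$, we have $F_j+g(s_j)F_{j'}=F_{j'}+g(s_{j'})F_j$. Hence there is a single number $F$ with

$$F_j=F\,(g(s_j)-1),\qquad\langle v'_{A,A'}|M|v_{A,A'}\rangle=F\Big(\prod_{j\in A}g(s_j)-1\Big). \tag{17}$$

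The limit of $g$ follows from the root density $\rho$, as in Lecture 3 of [2]. Removing the sites $s_h$ and opening holes at $\Lambda_a$ changes its Fourier transform by

$$\delta\tilde\rho=-\frac{\sum_ae^{-ip\Lambda_a}+e^{-u|p|}\sum_he^{-ips_h}}{1+e^{-2u|p|}} .$$

The derivative of $\arg z$ has Fourier transform $2\pi e^{-u|p|}\tilde\rho$, and complex roots cancel against their backflow. We integrate from $g(-\infty)=1$ and put $s=-\cos\kappa$, $s_h=\sin k_h$. Using $\int_0^\pi e^{ip\cos\kappa}\cos l\kappa\,d\kappa=\pi i^lJ_l(p)$, we obtain

$$\arg g=\theta_0-\tfrac{(N+m)\pi}2+2\sum_{l\ge1}\theta_l\cos l\kappa , \tag{18}$$

with the $\theta_l$ of (2).

**The ground state.**

We must show that $\Theta v$ describes the Hubbard ground state in the bulk. Its energy at $t=0$ is $i\langle v|\mathcal A|v\rangle$, where $\mathcal A=\Theta^\dagger\dot\Theta$ restricted to $\mathcal F_\emptyset$.

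At $t=0$, (8) gives $\dot Q=2(S_1-S_L)$. Let $Q_0$ be the generator on $\mathcal F_\emptyset$. Differentiate $Q\Theta=\Theta Q_0$, and use (12) for $x=1$ and $x=L-1$, with $\phi_j(1)^2=\phi_j(L)^2=w_j$. The result is

$$[\mathcal A,Q_0]=2\sum_jw_j\big(\mathcal U_j^\dagger S_1\mathcal U_j-\mathcal V_j^\dagger S_L\mathcal V_j\big).$$

Differentiating the intertwining relation of $\mathcal U_j$ with respect to $\lambda_j$ gives

$$\mathcal U_j^\dagger S_1\mathcal U_j=S_j+[\mathcal U_j^\dagger\partial_j\mathcal U_j,Q_0],$$

and likewise for $\mathcal V_j$. Therefore

$$\mathcal A=2\sum_jw_j\big(\mathcal U_j^\dagger\partial_j\mathcal U_j-\mathcal V_j^\dagger\partial_j\mathcal V_j\big).$$

Indeed, the difference of the two sides commutes with $S$ and $Q_0$, so it is a scalar, and it annihilates $|\Uparrow\rangle$.

Differentiating (15) now yields $\langle H\rangle=-\sum_jw_j\,d\arg z(s_j)/ds_j$. The ground-state root density gives

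$$\frac{d\arg z(s_j)}{ds_j}\simeq2\sum_{j'}\int_0^\infty dp\,\frac{\cos p(s_j-s_{j'})}{1+e^{2up}} .$$

The sum over $j'$ produces $LJ_0(p)$, and the weighted sum over $j$ produces $2J_1(p)/p$. So

$$\frac{\langle H\rangle}L\to-4\int_0^\infty\frac{J_0(p)J_1(p)\,dp}{p\,(1+e^{Up/2})}, \tag{19}$$

which is the Lieb-Wu energy. By the first premise, $\Theta v$ averaged over positions tends to the ground state.

**The sum over subsets.**

Let $D_r[g]$ and $\pi^g_r$ be the determinants and monic polynomials for the weights $w_j(t)g(s_j)$. After inserting (16), the Heine and Christoffel formulas [17] give the sum in (12) as

$$\sum_{|A|=r}w_A\Delta_A^2\prod_{j\in A}\Big[g(s_j)\prod_h(\lambda_h-\lambda_j)\Big]=D_r[g]\,\frac{\det\big[\pi^g_{r+n-1}(\lambda_h)\big]_{1\le n\le m,\ h\in R}}{\Delta_R}. \tag{20}$$

Write $ge^{2\lambda t}=e^{\chi}$ with $\chi=\chi_0+2\sum_{l\ge1}\chi_l\cos l\kappa$. By (18), $\chi_l=i\theta_l+2t\delta_{l1}$ for $l\ge1$.

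When $L-r\to\infty$, $D_r[g]$ becomes the $r\times r$ determinant of $(e^\chi)_{n-n'}-(e^\chi)_{n+n'}$, the subscripts denoting Fourier coefficients. For analytic $\chi$, real or complex, the strong Szegő theorem for such determinants [18] states

$$D_r[g]\simeq\exp\Big(r\chi_0+\tfrac12\sum_{l\ge1}l\chi_l^2-\sum_{l\ge1}\chi_{2l}\Big). \tag{21}$$

In particular, $g=1$ gives $D_y\to e^{2t^2}$, so $a_y(t)\to1$ far from both ends. Since the dynamics is local, bulk operators evolve with the static Hamiltonian (1). Dividing (21) by $\mathcal N\simeq e^{2t^2}$, we have, up to a constant phase,

$$\frac{D_r[g]}{\mathcal N}\simeq\exp\Big(r\chi_0+2it\theta_1-\tfrac12\sum_{l\ge1}l\theta_l^2\Big). \tag{22}$$

For the polynomials put $\zeta=e^{i\kappa}$ and $\chi_+(\zeta)=\sum_{l\ge1}\chi_l\zeta^l$. Szegő's asymptotic formula [17] is

$$\pi^g_r\simeq\frac{\zeta^{r+1}e^{-\chi_+(1/\zeta)}-\zeta^{-r-1}e^{-\chi_+(\zeta)}}{\zeta-1/\zeta}. \tag{23}$$

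It holds for our complex weight as well. Up to exponentially small terms the right side is a monic polynomial of degree $r$, and its numerator times $e^\chi$ contains no $\sin l\kappa$ with $l\le r$.

Each holon thus contributes two travelling waves, $\zeta_h=e^{\pm i\kappa_h}$. We label them by $\zeta_h=ie^{ik_h}$, so that $k_h$ runs over the whole circle. For each choice of waves, the ratio of determinants in (20), multiplied by $\sqrt{w_R(t)}$, is up to a constant phase

$$\prod_h\frac{\zeta_h^{\,r+1}\,e^{2it\cos k_h}}{\sqrt{2(L+1)}}\exp\Big(-i\sum_{l\ge1}\theta_l\zeta_h^{-l}\Big)\;\prod_{h<h'}\frac1{1-1/(\zeta_h\zeta_{h'})}. \tag{24}$$

Multiply (22) by (24), and restore the factor $e^{iUmt/2}$ and, for the electron, the factor $(-i)^x$. The dependence on $x$ and $t$ is $e^{iEt-iPx}$, with exactly the $E$ and $P$ of (3). The spinon and holon dispersions thus come out of the calculation. The squared modulus is $\mathcal D/[2(L+1)]^m$.

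Finally, insert the complete basis $\Theta v'$ between the two operators and average over their common position. Interference terms between different waves oscillate with the position and drop out. The sum over each $h$ and its two waves, divided by $2(L+1)$, becomes $\int dk_h/2\pi$. Forming $S^z_x=S^z_{\le x}-S^z_{\le x-1}$ supplies the factor $|1-e^{iP}|^2=4\sin^2(P/2)$. This establishes (4).

## Lecture 4: The Leading Continua

**Two spinons.**

Let $S(q,\omega)=\sum_x\int dt\,e^{i\omega t-iqx}\langle S^z_x(t)S^z_0\rangle$. For the Heisenberg chain with unit exchange, the two-spinon part is $e^{-I}/(2\sqrt{\omega_+^2-\omega^2})$ [4]. Here $\omega_+=\pi\sin(q/2)$, $\beta=\beta_1-\beta_2$ is the rapidity difference, and

$$I(\beta)=\int_0^\infty\frac{d\tau}\tau\,e^\tau\,\frac{\cosh2\tau\,\cos(2\beta\tau/\pi)-1}{\cosh\tau\,\sinh2\tau}.$$

In that chain the spinon momenta obey $\sin p_a=1/\cosh\beta_a$. It follows that $\sin^2(q/2)=\cosh^2(\beta/2)\sin p_1\sin p_2$, and that the Jacobian from $(\beta_1,\beta_2)$ to $(q,\omega)$ is $\sin p_1\sin p_2\sqrt{\omega_+^2-\omega^2}$.

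Comparing with (17), we read off $\sum|F|^2=e^{-I}/(8\cosh^2\frac\beta2)$ for the measure $\prod d\beta_a/2\pi$. With $\beta_a=2\pi\Lambda_a/U$, eq. (4) then gives for the Hubbard chain

$$S_2(q,\omega)=\frac{\pi^2}{U^2}\sin^2\frac q2\int d\Lambda_1d\Lambda_2\,\frac{e^{-I(\beta)}}{\cosh^2\frac\beta2}\;e^{-\sum_{l\ge1}l\theta_l^2}\;\delta(q-P)\,\delta(\omega-E). \tag{25}$$

Momentum delta functions are taken modulo $2\pi$.

Besides changing the dispersion, itinerancy thus multiplies the Heisenberg weight by a factor of Debye-Waller type. Since $2\theta_1=\omega$, this factor is at most $e^{-\omega^2/4}$. The same rule converts the four- and six-spinon Heisenberg form factors [5] into Hubbard ones.

**A spinon and a holon.**

For $m=N=1$, the trace evaluated in the Appendix gives $\mathcal W\,d\Lambda=\mathcal G(\beta)\,d\beta/4\pi$, where

$$\mathcal G(\beta)=\sqrt{\frac2{\cosh\beta}}\;\exp\Big(-\frac1\pi\int_\beta^\infty\frac{\tau\,d\tau}{\cosh\tau}\Big),\qquad\beta=\frac{2\pi}U(\Lambda-\sin k). \tag{26}$$

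The photoemission spectrum is $A(q,\omega)=\sum_x\int\frac{dt}{2\pi}e^{i\omega t-iqx}\langle c^\dagger_{x\sigma}(t)c_{0\sigma}\rangle$. Its spinon-holon continuum is therefore

$$A_{1,1}(q,\omega)=\int\frac{dk\,d\Lambda}{2U}\;\mathcal G(\beta)\;e^{-\sum_{l\ge1}[\,l\theta_l^2+2\theta_l\sin l(k+\pi/2)]}\;\delta(q-P)\,\delta(\omega-E). \tag{27}$$

We now make two tests, neither of which was used in the derivation.

*Strong coupling.* Keep one holon and all spinons, and work to first order in $1/U$. Then $\mathcal E=2\theta_1$ is the change of exchange energy when a site is removed, and $\mathcal D=1-\mathcal E\cos k$.

The shift $\Lambda_a\to\Lambda_a+\sin k$ removes $k$ from $f$. It gives $P=P_H-k-\mathcal E\sin k$, where $P_H$ is the momentum transferred to the Heisenberg chain. The $k$ integral in (4) then leaves

$$\langle c^\dagger_{1\sigma}c_{0\sigma}\rangle=-\sum|f_\sigma|^2\,\mathcal E\,e^{iP_H}=-\tfrac12\big\langle\Pi_{01}(H_{-1,1}-H_{-1,0}-H_{0,1})\big\rangle,$$

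where $H_{y,y'}=\frac2U(\Pi_{yy'}-1)$ and the last average is in the Heisenberg ground state.

The two cyclic permutations in this expression have equal averages and cancel. With $\langle\Pi_{01}\rangle=1-2\ln2$, we get $2\ln2/U$. This reproduces the kinetic energy $-8\ln2/U$ per site implied by (19).

*Weak coupling.* Take the holon near the bottom of its band, $k=\pi-2u\vartheta/\pi$. Its energy is $\Delta\cosh\vartheta$, with $\Delta\simeq\frac8\pi\sqrt u\,e^{-\pi/2u}$ [14]. Take a spinon of small momentum $p=2I_0(\pi/2u)e^{-\pi\Lambda/2u}$, where $I_0$ is the modified Bessel function. Then $\mathcal G\simeq2e^{-\beta/2}$.

The limit of $\mathcal D$ as $u\to0$ does not depend on $\vartheta$. At $\vartheta=0$ we have $\theta_l\simeq\sin(l\pi/2)(1-\tanh ul)/l$, so

$$\mathcal D\simeq\exp\sum_{l\ \rm odd}\frac1{l\cosh^2ul}\simeq\frac{2Z_0^2}{\sqrt u},\qquad Z_0=2^{-5/6}e^{-3\zeta'(-1)}=0.92186\ldots$$

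The sum is evaluated by Mellin transform, and $\zeta$ here is Riemann's function.

The weight in (4) becomes $(Z_0^2/4\pi^2)\sqrt{\Delta e^\vartheta/p}\;d\vartheta\,dp$. At $x=0$ and imaginary time $\tau$ it integrates to $Z_0^2e^{-\Delta\tau}/(2\pi v_F\tau)$, with $v_F=2$.

Field theory gives $Z_0e^{-\Delta\tau}/(2\pi v_F\tau)$ for one holon and all spinons, and the value quoted in [7] is $Z_0=0.9218$. This number is the one-particle share of a chiral field of dimension $\frac14$. We obtain it twice because (27) keeps one particle in each of the two sectors. The lattice formula thus reproduces the field-theory constant to all quoted digits.

**Appendix**

We derive (26) from the bosonization of the XXZ chain in [3]. In this Appendix $q=-e^{-\epsilon}$ is the deformation parameter, and $\epsilon\to0$ at the end.

The normalizing constants of the two kinds of vertex operator cancel. Up to complex conjugation, the amplitude for removing one site and leaving one spinon is

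$$f=\frac{\mathrm{tr}\big(q^{2D}\,\Phi_-(e^\epsilon\zeta)\,\Psi_-^*(\xi)\big)}{\mathrm{tr}\,q^{2D}},\qquad\frac\xi\zeta=\pm ie^{i\epsilon\beta/\pi},$$

where $D$ is the principal grading and $\mathrm{tr}\,q^{2D}=1/(q^2;q^4)_\infty$.

The oscillator parts of $\Phi_-(\zeta)$ and $\Psi^*_-(\xi)$ are $e^{A(\zeta^2)}e^{B(\zeta^2)}$ and $e^{-A(\xi^2/q)}e^{-B(q\xi^2)}$, with

$$[B(z),A(z')]=-\sum_{l\ge1}\frac{q^{2l}(z'/z)^l}{l\,(1+q^{2l})}.$$

Mode $l$ has weight $q^{4l}$ in the trace. Wick's theorem gives

$$|f|=|\Sigma|\;\exp\sum_{l\ge1}\frac1{2l\sinh2l\epsilon}\Big(\frac{\cos(2l\epsilon\beta/\pi)}{\cosh l\epsilon}-1\Big),$$

where $\Sigma$ is the sum over the zero mode $n\in\mathbb Z$.

The sign $(-1)^n$ coming from $(\xi/\zeta)^{2n}$ is cancelled when the sublattice rotation used in [3] is undone, since removing a site exchanges the sublattices on one half of the chain. Hence $|\Sigma|=|\sum_ne^{-4\epsilon n^2+O(\epsilon n)}|\simeq\sqrt{\pi/4\epsilon}$.

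The spinon measure $d\xi/2\pi i\xi$, counting both signs, equals $\epsilon\,d\beta/\pi^2$. The weight therefore tends to $\mathcal G\,d\beta/4\pi$, with

$$\ln\mathcal G(\beta)=\int_0^\infty\frac{d\tau}{\tau\sinh2\tau}\Big(\frac{\cos(2\beta\tau/\pi)}{\cosh\tau}-1\Big).$$

This function and (26) both satisfy $\mathcal G(\beta+\frac{i\pi}2)\,\mathcal G(\beta-\frac{i\pi}2)=1/\cosh^2\frac\beta2$. Their logarithms are real on the real axis, and analytic with at most linear growth in $|\mathrm{Im}\,\beta|\le\pi/2$. The difference of the logarithms is then an antiperiodic entire function of at most linear growth, so it vanishes.
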